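# Allard's theorem for almost stationary varifolds: the endpoint case and the sharp Dini condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bourni and Volkmann proved Allard's theorem for varifolds whose first variation is a distribution decaying like $r^\alpha$ on balls of radius $r$. We measure the first variation in a weaker norm and remove the decay assumption. For integral varifolds, smallness at every scale gives a bi-Hölder disc, and a square-Dini condition gives a bi-Lipschitz disc. For real multiplicities $\theta\ge1$, a Dini condition gives a $C^1$ graph, and without it the support need not be a manifold. This settles the question at the end of their paper. The proofs also apply to anisotropic integrands in every codimension.

## 1. Introduction

Throughout, $N=n+k$, and $V=\mathbf v(M,\theta)$ is a rectifiable $n$-varifold in an open subset of $\mathbb R^N$ with $\theta\ge1$. We write $\mu=\theta\mathcal H^n\llcorner M$ and $\Sigma=\operatorname{spt}\mu$, and $S=S(w)$ is the approximate tangent plane. Elements of the Grassmannian $\mathbb G$ of $n$-planes are identified with orthogonal projections. The volume of the unit $n$-ball is $\omega_n$.

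### 1.1 Known results

Allard [A1] proved that $\Sigma$ is locally a $C^{1,1-n/p}$ graph if the mass ratio is close to $1$ and the mean curvature $H$ is small in $L^p$, $p>n$. Bourni and Volkmann [BV] obtained a $C^{1,\alpha}$ graph with the hypothesis on $H$ replaced by
$$|\delta V(X)|\le\omega(r)\int\|DX\circ S\|\,d\mu\qquad\text{for all }X\in C^1_c(B_r(z);\mathbb R^N),\tag{1.1}$$
where $\omega(r)=Kr^\alpha$. They asked what happens for a general modulus $\omega(r)\to0$. By analogy with [AP], they expected $\Sigma$ to be $\alpha$-Hölder regular for every $\alpha<1$. I know of no earlier answer.

The strongest related results that I know assume that the first variation is represented by a mean curvature function.

* In the critical case $n=2$, $H\in L^2$, Zhou [Z] proved bi-Hölder regularity, and Bi and Zhou [BZ1] proved bi-Lipschitz regularity for integral varifolds. As reported in [BZ2], critical bi-Hölder regularity for integral varifolds also follows from work of Menne.
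* For anisotropic integrands, Michael–Simon inequalities were recently proved by Firester and Tsiamis [FT] and by De Philippis, Gennaioli, Pigati and Rindler [DGPR]. Building on these and on [A2, DRT], De Rosa, Firester and Tsiamis [DFT] proved an Allard theorem for $C^2$ integrands satisfying condition (Q) below. It treats integral varifolds with $H\in L^p$, $p>n$, and gives $C^{1,\alpha}$ for some $\alpha<\frac12(1-\frac np)$.

### 1.2 Setting

Let $F\in C^3(\mathbb G;(0,\infty))$ and put $\nu=F(S)\mu$. The first variation of $\int F(S)\,d\mu$ has the form
$$\delta_FV(X)=\int\operatorname{tr}(\Pi_S\,DX)\,d\nu,$$
where $\Pi_S$ is a linear projection onto $S$, in general oblique, which is a $C^2$ function of $S$. In the notation of [DFT, §2], $\Pi_S=B_F(S)^t/F(S)$. We assume the quadratic exposed condition of [JKL]:

**(Q)** There are uniformly bounded matrices $\mathcal N_T$, $T\in\mathbb G$, such that $\mathcal N_T|_T=0$ and $\operatorname{tr}(\Pi_S\mathcal N_T)\ge|S-T|^2$ for all $S\in\mathbb G$.

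The setting of [BV] is $F\equiv1$. There $\Pi_S=S$, and (Q) holds with $\mathcal N_T=2T^\perp$.

Define the scale-invariant *defect*
$$\mathbf d(z,r)=\frac{\sup\{\delta_FV(X):X\in C^1_c(B_r(z);\mathbb R^N),\ \|DX\|_\infty\le1\}}{r^n+\mu(B_r(z))}.$$
Condition (1.1) implies $\mathbf d(z,r)\le\omega(r)$. The defect involves the $L^\infty$ norm of $DX$, whereas (1.1) involves its $L^1$ norm.

A varifold $V$ in $B_4=B_4(0)$ satisfies $(\mathrm H_\delta)$ if:

1. $0\in\Sigma$ and $\mu(B_4)\le(1+\delta)\omega_n4^n$;
2. either $F\equiv1$, or $\int|S-T|^2d\mu\le\delta$ for some $T\in\mathbb G$;
3. $\mathbf d(z,r)\le\delta$ whenever $z\in\Sigma$ and $B_r(z)\subset B_4$.

All constants may depend on $n,k,F$.

### 1.3 New results

**Theorem A (integer multiplicity, no decay).** *There is $\gamma>0$, and for each $\tau\in(0,\frac1{10})$ there is $\delta>0$, such that every integral $V$ satisfying $(\mathrm H_\delta)$ has the following properties.*

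*(a) $\mu=\mathcal H^n\llcorner\Sigma$ in $B_1$, and for $z\in\Sigma\cap B_1$ and $r\le\gamma$,*
$$\Big|\frac{\mu(B_r(z))}{\omega_nr^n}-1\Big|+\min_{T\in\mathbb G}r^{-n}\int_{B_r(z)}|S-T|^2d\mu\le\tau.$$

*(b) $\Sigma\cap B_\gamma=g(P)\cap B_\gamma$, where $P$ is an $n$-plane and $g$ is a homeomorphism of $\mathbb R^N$ with*
$$C^{-1}|x-y|^{1+\tau}\le|g(x)-g(y)|\le C|x-y|^{1-\tau}\qquad\text{for }|x-y|\le\gamma.$$

*(c) Suppose $\mathbf d(z,r)\le\omega(r)$ for $z\in\Sigma\cap B_3$ and $r\le1$. If $\omega(r)\to0$ as $r\to0$, then near each point of $\Sigma\cap B_1$ there are such parametrizations with exponents arbitrarily close to $1$. If $\int_0^1\omega(r)^2\frac{dr}r<\infty$, then $g$ can be taken bi-Lipschitz.*

**Theorem B (real multiplicity, Dini condition).** *For $\sigma,\tau\in(0,1)$ there is $\delta>0$ with the following property. Suppose that $V$ satisfies $(\mathrm H_\delta)$ and*
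$$\int_0^1\mathbf d(z,s)\frac{ds}s\le\delta\qquad\text{for all }z\in\Sigma\cap B_3.\tag{1.2}$$
*Then $\Sigma$ coincides in $B_{1/20}$ with the graph of a $\tau$-Lipschitz map $f:T_0\cap B_{1/20}\to T_0^\perp$, for some $T_0\in\mathbb G$. On $\Sigma\cap B_{1/20}$, the functions $S$ and $\theta$ have everywhere defined representatives with $|\theta-1|\le\tau$ and*
$$|S(z)-S(w)|+|\theta(z)-\theta(w)|\le C_\sigma\big(\Omega(z,|z-w|)+\Omega(w,|z-w|)\big),\tag{1.3}$$
*where*
$$\Omega(z,r)=\tau r^\sigma+\int_0^1\min\{1,(r/s)^\sigma\}\,\mathbf d(z,s)\frac{ds}s.$$
*In particular, if $\mathbf d(z,r)\le\omega(r)$ with $\int_0^1\omega(r)\frac{dr}r\le\delta$, then $f\in C^1$ and $\theta$ is continuous. If $\mathbf d(z,r)\le\alpha\delta r^\alpha$ with $0<\alpha<\sigma$, then $\|f\|_{C^{1,\alpha}}+\|\theta-1\|_{C^{0,\alpha}}\le C_{\alpha,\sigma}\tau$.*

**Theorem C (sharpness).** *Let $F\equiv1$ and $\delta>0$. Let $\omega:(0,\infty)\to(0,1]$ be nondecreasing, with $\omega(r)/r$ nonincreasing and $\int_0^1\omega(r)\frac{dr}r=\infty$.*

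*(a) If $n\ge2$, there is a varifold with real multiplicity $\theta\ge1$ that satisfies $(\mathrm H_\delta)$, and (1.1) with modulus $\delta\omega$, but whose support is not a topological manifold near $0$.*

*(b) There is a unit-density varifold that satisfies $(\mathrm H_\delta)$ and $\mathbf d(z,r)\le\delta\omega(r)$, but whose support is not a graph over any $n$-plane near $0$.*

The last statement of Theorem B contains the main theorem of [BV]. The regularity that [BV] expected for general moduli holds for integral varifolds by Theorem A(c), and fails for real multiplicities by Theorem C(a).

The theorems also give new results when a mean curvature exists. Below, $L^{n,q}$ denotes the Lorentz space with respect to $\mu$.

**Corollary D.** *Let $n\ge2$ and $\delta_FV(X)=-\int H\cdot X\,d\mu$. Assume items 1 and 2 of $(\mathrm H_\delta)$ with $\delta$ small. Then near $0$ the support is:*

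* *a bi-Hölder disc, if $V$ is integral and $\|H\|_{L^{n,\infty}}$ is small;*
* *a bi-Lipschitz disc, if in addition $H\in L^{n,2}$;*
* *a $C^1$ graph, if $\theta\geq1$ is real and $\|H\|_{L^{n,1}}$ is small;*
* *a $C^{1,1-n/p}$ graph, if $\theta\ge1$ is real and $\|H\|_{L^p}$ is small, $n<p<\infty$.*

*Proof.* Let $H^*$ be the decreasing rearrangement of $|H|$, and let $H^{**}(t)=\frac1t\int_0^tH^*$. With $t=r^n+\mu(B_r(z))$,
$$\mathbf d(z,r)\le\frac rt\int_{B_r(z)}|H|\,d\mu\le rH^{**}(t)\le rH^{**}(r^n)=:\omega(r).$$
Hardy's inequality gives $\|\omega\|_{L^q(dr/r)}\le C\|H\|_{L^{n,q}}$, and Hölder's inequality gives $\omega(r)\le r^{1-n/p}\|H\|_{L^p}$. Apply Theorems A and B. ∎

Since $L^{2,2}=L^2$, the second item extends the bi-Lipschitz conclusion of [BZ1] to all dimensions and to anisotropic integrands. Compared with [DFT], we reach the critical case, real multiplicities and the exponent $1-n/p$. We do require $F\in C^3$, where [DFT] requires only $C^2$.

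**Method.** There is no monotonicity formula in this setting. Section 2 obtains a lower density bound by extending the entropy argument of [DGPR], which builds on work of Gennaioli and Rindler, to first variations that are not measures. Section 4 proves decay of a version of Tolsa's $\alpha$-numbers [T], with an error *linear* in the defect. The usual $L^2$ excess would lose a square root here. Lipschitz approximation is replaced by weak-$L^1$ estimates combined with positivity, an idea from Allard's strong constancy lemma [A2].

## 2. A lower density bound

Let $\mathcal K$ be the convex hull of $\{\Pi_S^t:S\in\mathbb G\}$. It is compact, and all its elements have rank at least $n$. Indeed, suppose that the image of a convex combination $\sum t_i\Pi_{S_i}$ lies in some $T\in\mathbb G$. Then (Q) gives $0\ge\sum t_i|S_i-T|^2$, so the combination equals $\Pi_T$.

**Proposition 2.1.** *If $V$ is a varifold in $B_1$ with $0<\mu(B_1)\le\frac12$, then*
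$$\mu(B_{1/2})\le C\,\mathbf d(0,1)+\frac{C\mu(B_1)}{\log(1/\mu(B_1))}.$$

Steps 3 and 5 below follow [DGPR]. Steps 2 and 4 handle the new error term.

*Proof.* **Step 1: set-up.** By the Hahn–Banach and Riesz theorems, there is a matrix-valued measure $E$ on $B_1$ with
$$|E|(B_1)\le C\mathbf d(0,1),\qquad\operatorname{div}(\Pi_S^t\nu-E)=0\ \text{ in }B_1.$$
The divergence is taken row by row. Divide $\nu$ and $E$, but not $\mu$, by a common constant so that $m=\nu+|E|$ is a probability measure. It suffices to prove
$$\nu(B_{1/2})\le C|E|(B_1)+\frac C{\log(1/\mu(B_1))}.\tag{2.1}$$

Fix $\chi\in C_c^\infty(B_1;[0,1])$ equal to $1$ on $B_{3/4}$, and put $\mathsf A=\chi(\Pi_S^t\nu-E)$. Then $|\mathsf A|+|\operatorname{div}\mathsf A|\le Cm$ on $\mathbb R^N$. With $p_s(z)=(4\pi s)^{-N/2}e^{-|z|^2/4s}$, define functions of $(z,s)$ by
$$U=p_s*m,\qquad A=\frac{p_s*\mathsf A}U,\qquad q=\frac{p_s*|E|}U,\qquad q'=\frac{p_s*((1-\chi)\nu)}U.$$
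The matrix $A$ is bounded. By convexity of $\mathcal K$, we have $\operatorname{dist}(A,\mathcal K)\le C(q+q')$. So there is $c_1>0$ such that $A$ has at least $n$ singular values $\ge c_1$ outside
$$\mathrm{Bad}_s=\{q(\cdot,s)>2c_1\}\cup\{q'(\cdot,s)>c_1\}.$$

**Step 2: selection of good points.** Put $\bar q(w)=\sup_{s>0}\,(p_s*q(\cdot,s))(w)$. We claim that
$$\int\bar q^{\,2}dm\le4|E|(B_1).\tag{2.2}$$
Let $\xi$ be a random point with law $m$. Put $Z_s=\xi+W_{2s}$, where $W$ is an independent Brownian motion, and let $g=d|E|/dm\in[0,1]$. Then
$$q(Z_s,s)=\mathbb E\big[g(\xi)\mid Z_t,\ t\ge s\big]$$
is a reverse martingale, and $(p_s*q(\cdot,s))(\xi)=\mathbb E[q(Z_s,s)\mid\xi]$. The inequalities of Jensen and Doob give
$$\mathbb E\,\bar q(\xi)^2\le\mathbb E\sup_sq(Z_s,s)^2\le4\,\mathbb E\,g(\xi)^2,$$
which proves (2.2).

Consider compact sets $K\subset M\cap B_{1/2}\cap\{\bar q\le c_1\}$ that are covered by finitely many Lipschitz images of bounded subsets of $\mathbb R^n$. By (2.2), the supremum of $\nu(K)$ over these sets is at least $\nu(B_{1/2})-C|E|(B_1)$. Also $\mathcal H^n(K)\le\mu(B_1)$, because $\theta\ge1$. So (2.1) follows if we prove, for each such $K$ with $b:=\nu(K)>0$, that
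$$b\log(1/\mathcal H^n(K))\le C.\tag{2.3}$$

Put $\rho=p_s*(\nu\llcorner K)\le U$. All our measures have bounded support. Hence, locally uniformly in $s>0$, $U$ has Gaussian decay, while the derivatives of $\log U$, $\log\rho$, $A$ and $q$ grow at most polynomially in $z$. This justifies the integrations by parts below.

**Step 3: energy bounds.** If $Y=p_s*(\varphi m)/U$ with $\varphi$ bounded, then
$$\frac d{ds}\int U\,\Phi(Y)\,dz=-\int U\,\Phi''(Y)|\nabla Y|^2dz.$$
Apply this with $\Phi(Y)=Y^2$ to $q$ and to the entries of $A$. Apply it with $\Phi(Y)=Y\log Y$ to $Y=\rho/U\in(0,1]$. This gives
$$\int_0^1\!\!\int\Big(U|\nabla A|^2+U|\nabla q|^2+\rho\,|\nabla\log(\rho/U)|^2\Big)dz\,ds\le C.$$
Moreover $A\nabla\log U=(p_s*\operatorname{div}\mathsf A)/U-\operatorname{div}A$, and the first term on the right is bounded. Therefore
$$\int_0^1\!\!\int\rho\,\big(|\nabla A|^2+|\nabla q|^2+|A\nabla\log\rho|^2\big)\,dz\,ds\le C.\tag{2.4}$$

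**Step 4: the bad set.** For $w\in K$, the mean of $q(\cdot,s)$ under $p_s(z-w)\,dz$ is at most $c_1$. Chebyshev's inequality and the Gaussian Poincaré inequality give
$$\int_{\{q>2c_1\}}p_s(z-w)\,dz\le\frac{2s}{c_1^2}\int p_s(z-w)|\nabla q|^2dz.$$
Integrating in $w$ yields $\int_{\{q>2c_1\}}\rho\le Cs\int\rho|\nabla q|^2$.

Next, $\rho q'\le\min\{\rho,\ p_s*((1-\chi)\nu)\}$. Use the first bound outside $B_{5/8}$ and the second inside. Gaussian tail estimates then give $\int\rho q'\le Cs$. By (2.4) we conclude that
$$\int_0^1\int_{\mathrm{Bad}_s}\rho\,dz\,\frac{ds}s\le C.\tag{2.5}$$

**Step 5: entropy.** Let $Q=\psi(A^tA)$, where $\psi:\mathbb R\to[0,1]$ is smooth, vanishes near $0$, and equals $1$ on $[c_1^2,\infty)$. Then
$$0\le Q\le I,\qquad|Qv|\le C|Av|,\qquad|\nabla Q|\le C|\nabla A|,$$
and $\operatorname{tr}Q^2\ge n$ outside $\mathrm{Bad}_s$.

The matrix $\nabla^2\log\rho+I/(2s)$ is a positive multiple of a covariance matrix, so it is nonnegative. Hence
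$$-\operatorname{tr}\big((I-Q^2)\nabla^2\log\rho\big)\le\frac{k+n\mathbf 1_{\mathrm{Bad}_s}}{2s}.$$
For each column $e$ of $Q$, integration by parts gives
$$-\int\rho\,\nabla^2\log\rho\,(e,e)=\int\rho\Big[(\operatorname{div}e+e\cdot\nabla\log\rho)^2-\operatorname{tr}\big((De)^2\big)\Big].$$
The right side is at most $C\int\rho(|\nabla A|^2+|A\nabla\log\rho|^2)$.

The entropy $\mathcal E(s)=\int\rho\log\rho$ satisfies $-\mathcal E'=-\int\rho\,\Delta\log\rho$ and $\mathcal E(1)\le0$. Adding the estimates above and using (2.4) and (2.5), we obtain
$$\mathcal E(s)\le\frac{kb}2\log\frac1s+C\qquad(0<s<1).\tag{2.6}$$

For a lower bound, put $G_s=e^{-\operatorname{dist}(\cdot,K)^2/4s}$. Jensen's inequality and $\int\rho\operatorname{dist}(\cdot,K)^2\le2Nsb$ give
$$\mathcal E(s)\ge b\log\frac b{\int G_s}-\frac{Nb}2.$$
The $n$-dimensional Minkowski content of $K$ equals $\mathcal H^n(K)$ [F, 3.2.39]. Thus $\int G_s=(4\pi s)^{k/2}(\mathcal H^n(K)+o(1))$ as $s\to0$. On comparing with (2.6), the terms in $\log s$ cancel, and (2.3) follows. ∎

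**Corollary 2.2.** *There are $c_0,\delta_0>0$ such that item 3 of $(\mathrm H_{\delta_0})$ implies*
$$\mu(B_r(z))\ge c_0r^n\qquad\text{whenever }z\in\Sigma,\ B_r(z)\subset B_4.\tag{2.7}$$

*Proof.* Put $\Theta(z,r)=r^{-n}\mu(B_r(z))$. By Proposition 2.1 and scaling, we can choose first $c<\omega_n$ and then $\delta_0$ so that $\Theta(z,r)\le c$ implies $\Theta(z,r/2)\le c$ for all the balls in (2.7).

Suppose $\Theta(z,r)\le2^{-n}c$. Choose $w\in\Sigma\cap B_{r/2}(z)$ at which the density exists and is at least $1$. Then $\Theta(w,2^{-j}r)\le c<\omega_n$ for all $j\ge1$, a contradiction. ∎

## 3. A linear lemma

Let $R=1/(100\sqrt n)$ and $D_j=(-jR,jR)^n$.

**Lemma 3.1.** *Let $\mathcal L$ be a square, homogeneous, second-order system on $\mathbb R^n$ with constant coefficients bounded by $\Lambda$. Assume that its symbol satisfies $|\mathcal L(\xi)^{-1}|\le\Lambda|\xi|^{-2}$. Let $u\in L^1(D_4)$ satisfy, for all $\psi\in C_c^\infty(D_4)$,*
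$$\Big|\int u\cdot\mathcal L^*\psi\Big|\le b_1\|D\psi\|_\infty+b_2\|D^2\psi\|_\infty,\qquad\Big|\int u\cdot\psi\Big|\le b_0\|D\psi\|_\infty.$$
*Then $u=v+u_1+u_2$ a.e. in $D_2$, where*
$$\|v\|_{C^2(D_2)}\le C(b_0+b_1+b_2),\qquad\|u_1\|_{L^1(D_2)}\le Cb_1,\qquad|D_2\cap\{|u_2|>t\}|\le\frac{Cb_2}t$$
*for all $t>0$. The constant depends only on $\Lambda$ and the dimensions.*

*Proof.* By Hahn–Banach, $\mathcal Lu=\sum\partial_if_i+\sum\partial_{ij}g_{ij}$ in $D_4$, where $f_i$ and $g_{ij}$ are measures of mass at most $Cb_1$ and $Cb_2$ respectively.

Let $\Gamma$ be the standard fundamental solution of $\mathcal L$. Then $|\nabla\Gamma(x)|\le C|x|^{1-n}$, and convolution with $\partial_{ij}\Gamma$ is of weak type $(1,1)$ by the Calderón–Zygmund theorem. Denote mollification by a superscript $\varepsilon$, and put
$$u_{1,\varepsilon}=\sum\partial_i\Gamma*f_i^\varepsilon,\qquad u_{2,\varepsilon}=\sum\partial_{ij}\Gamma*g_{ij}^\varepsilon,\qquad v_\varepsilon=u^\varepsilon-u_{1,\varepsilon}-u_{2,\varepsilon}.$$
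The first two functions obey the required bounds, and $\mathcal Lv_\varepsilon=0$ in $D_3$. Moving one derivative from $\partial_{ij}\Gamma$ onto the test function gives
$$\Big|\int v_\varepsilon\cdot\psi\Big|\le C(b_0+b_1+b_2)\|D\psi\|_\infty\qquad\text{for }\psi\in C_c^\infty(D_3).$$
Interior elliptic estimates now bound $\|v_\varepsilon\|_{C^3(D_2)}$ by $C(b_0+b_1+b_2)$.

Along a sequence $\varepsilon\to0$, the functions $v_\varepsilon$ converge in $C^2(D_2)$, while $u^\varepsilon$ and $u_{1,\varepsilon}$ converge in $L^1(D_2)$. So $u_{2,\varepsilon}$ also converges in $L^1(D_2)$, and all the bounds pass to the limit. ∎

## 4. Improvement of flatness

For an affine $n$-plane $P$ parallel to $T\in\mathbb G$ and a number $\vartheta\ge0$, define
$$\mathbf a(z,r;P,\vartheta)=r^{-n-1}\sup_\zeta\Big|\int\zeta\,d\nu-\vartheta F(T)\int_P\zeta\,d\mathcal H^n\Big|.$$
The supremum is over $1$-Lipschitz functions with compact support in $B_r(z)$. The directions of planes $P',P_j$ are denoted $T',T_j$.

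In this section $V$ is a varifold in $B_1$, $0\in\Sigma$, and the bound (2.7) holds for balls contained in $B_1$. The statements will be used after translation and scaling.

**Lemma 4.1.** *Suppose $\mathbf a(0,1;P,\vartheta)\le t$, where $t$ is small and $0\le\vartheta\le\frac32$.*

*(i) We have $\mu(B_{1/2})\le C$ and $\int_{B_{1/2}}\operatorname{dist}(\cdot,P)\,d\mu\le Ct$. Also $\operatorname{dist}(\cdot,P)\le Ct^{1/(n+1)}$ on $\Sigma\cap B_{1/2}$.*

*(ii) If $\vartheta\ge\frac12$, then $\operatorname{dist}(\cdot,\Sigma)\le Ct^{1/(n+1)}$ on $P\cap B_{1/2}$.*

*(iii) If also $\mathbf a(0,1;P',\vartheta')\le t$ and $\vartheta,\vartheta'\ge\frac12$, then*
$$|T-T'|+|\vartheta-\vartheta'|+|\operatorname{dist}(0,P)-\operatorname{dist}(0,P')|\le Ct.$$

*Proof.* For $w\in\Sigma\cap B_{1/2}$, test with $(s-|\cdot-w|)_+$, where $s=\min\{\operatorname{dist}(w,P),\frac14\}$. By (2.7), $s^{n+1}\le Ct$. This does not use the upper bound on $\vartheta$. Exchanging the roles of $P$ and $\Sigma$ proves (ii). In particular, $P$ and $P'$ pass close to $0$.

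Let $\chi\in C_c^\infty(B_1;[0,1])$ equal $1$ on $B_{1/2}$. Testing with $\chi$ and with $\chi\operatorname{dist}(\cdot,P)$ proves the rest of (i).

In (iii), the second test function gives $\int_{P'\cap B_{1/2}}\operatorname{dist}(\cdot,P)\,d\mathcal H^n\le Ct$. On $P'$ the integrand is the norm of an affine map. By equivalence of norms on affine maps, the directions of $P$ and $P'$, and their points nearest to $0$, differ by at most $Ct$. Testing with $\chi$ then gives $|\vartheta-\vartheta'|\le Ct$. ∎

**Proposition 4.2.** *For $\sigma\in(0,1)$ there are $\eta\in(0,\frac1{100})$, $\varepsilon_1>0$ and $C_1\geq1$ with the following property. Suppose*
$$0\le\vartheta\le\tfrac32,\qquad\mathbf a(0,1;P,\vartheta)\le a,\qquad\int_{1/4}^{1/2}\mathbf d(0,s)\frac{ds}s\le d,\qquad0<\lambda:=a+d\le\varepsilon_1.$$
*Then there are $P'$ and $\vartheta'\ge0$ such that:*

1. *$\mathbf a(0,\eta;P',\vartheta')\le\eta^\sigma a+C_1d$;*
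2. *$|T'-T|+|\vartheta'-\vartheta|+\int_{B_\eta}|S-T|^2d\mu\le C_1\lambda$;*
3. *$\vartheta\ge1-C_1\sqrt\lambda$, and $|\vartheta-1|\le C_1\sqrt\lambda$ if $V$ is integral.*

*Proof.* The constants $c,C$ in this proof do not depend on $\eta$ or $\sigma$.

**Step 1: coordinates.** Let $w_0$ be the point of $P$ nearest to $0$. Write $w=w_0+x+y$ with $x\in T$ and $y\in\ker\Pi_T$, and identify these two spaces isometrically with $\mathbb R^n$ and $\mathbb R^k$. Put $Z_j=D_j\times\{|y|<R\}$. By Lemma 4.1, $Z_5\Subset B_{1/4}$, and with $h=C\lambda^{1/(n+1)}$,
$$|w_0|\le h,\qquad|y|\le h\ \text{ on }\Sigma\cap Z_5,\qquad\int_{Z_5}|y|\,d\nu\le C\lambda.\tag{4.1}$$
Put $\kappa=h\lambda+d$. Then $ch^{n+2}\le\kappa\le2\lambda$, so
$$h\log(1/\kappa)\le C.\tag{4.2}$$

Let $X$ be a $C^1$ field that vanishes for $x$ outside a compact subset of $D_5$. Multiply it by a fixed cutoff in $y$, equal to $1$ for $|y|\le R/2$. By (4.1) and $\mu(B_{1/2})\le C$,
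$$\Big|\int_{Z_5}\operatorname{tr}(\Pi_SDX)\,d\nu\Big|\le Cd\,\sup_{Z_5}|DX|.\tag{4.3}$$

Write $\Pi_S$ in blocks $\Pi^{xx},\Pi^{xy},\Pi^{yx},\Pi^{yy}$, with the first index denoting the target. A plane $S$ near $T$ has the form $\{y=px\}$, with $|p|$ comparable to $|S-T|$. Since $\Pi_S$ projects onto $S$,
$$\Pi^{yx}=p\,\Pi^{xx},\qquad\Pi^{yy}=p\,\Pi^{xy},\qquad\Pi^{xx}+\Pi^{xy}p=I.$$
The block $\Pi^{xy}$ vanishes at $p=0$, so $\Pi^{xy}=L(p)+O(|p|^2)$ for a linear map $L$. It follows that, for all $S\in\mathbb G$,
$$|\Pi^{xx}-I|+|\Pi^{xy}-L(\Pi^{yx})|\le C|S-T|^2.\tag{4.4}$$

Let $\mathcal N=\mathcal N_T$. Since $\mathcal N|_T=0$,
$$\operatorname{tr}(\Pi_S\mathcal N)=\operatorname{tr}(\mathcal N^{xy}\Pi^{yx})+\operatorname{tr}(\mathcal N^{yy}\Pi^{yy}).$$
Expand (Q) at $p=0$. The first-order term gives $\mathcal N^{xy}=0$, that is, $\Pi_T\mathcal N=0$. The second-order term gives
$$\operatorname{tr}\big(\mathcal N^{yy}p\,L(p)\big)\ge c|p|^2.$$
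Define a $k\times k$ system by $\int\psi\cdot\mathcal Lv=-\int\operatorname{tr}(D\psi\,L(Dv))$. Taking $p=e\otimes\xi$ above shows that $|\mathcal L(\xi)e|\ge c|\xi|^2|e|$. So Lemma 3.1 applies to $\mathcal L$, uniformly in $T$.

**Step 2: the tilt.** Use (4.3) with $X=\zeta(x)^2\mathcal Ny$, where $\zeta\in C_c^\infty(D_5;[0,1])$ equals $1$ on $D_4$. Since $\Pi_S\mathcal N=(\Pi_S-\Pi_T)\mathcal N$,
$$\operatorname{tr}(\Pi_SDX)\ge\zeta^2|S-T|^2-C\zeta|S-T||y|.$$
Young's inequality and (4.1) give
$$\int_{Z_4}|S-T|^2d\nu\le C\kappa.\tag{4.5}$$

**Step 3: projection.** Let $J(S)$ be the Jacobian of $\Pi_T|_S:S\to T$, and put $j(S)=F(S)/(F(T)J(S))$. Fix $t_0>0$ so that $|j(S)-1|\le C|S-T|\le\frac1{20}$ whenever $|S-T|\le t_0$. Let
$$M'=\{w\in M\cap Z_4:|S(w)-T|\le t_0\},\qquad\nu'=F(T)^{-1}\nu\llcorner M'.$$
By (4.5), $\nu(Z_4\setminus M')\le C\kappa$. By the area formula, the images of $\nu'$ and $y\nu'$ under $w\mapsto x$ have Lebesgue densities
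$$m(x)=\sum\theta\,j(S),\qquad u(x)=\sum\theta\,j(S)\,y,$$
where the sums run over the points of $M'$ above $x$. Above almost every point of
$$D^*=\{x\in D_1:0<m(x)<\tfrac{19}{10}\}$$
there is exactly one point of $M'$, and it has $1\le\theta<2$.

Take $X=(\varphi(x),0)$ in (4.3), and use (4.4) and (4.5). This gives
$$\Big|\int m\operatorname{div}\varphi\Big|\le C\kappa\|D\varphi\|_\infty\qquad\text{for }\varphi\in C_c^\infty(D_4;\mathbb R^n).\tag{4.6}$$

For $\psi\in C_c^\infty(D_4;\mathbb R^k)$, define the $n\times k$ matrix $G(x)$ by $\operatorname{tr}(Gp)=\operatorname{tr}(D\psi\,L(p))$ for all $p$. Then $\operatorname{div}_x(Gy)=y\cdot\mathcal L^*\psi$. Let $Y(y)$ be a smooth map with $Y(y)=y$ for $|y|\le2h$, $|Y|\le Ch$ and $|DY|\le C$. For $X=(G(x)Y(y),-\psi(x))$ we have, on $\Sigma\cap Z_4$,
$$\operatorname{tr}(\Pi_SDX)=\operatorname{tr}\big(D_x(Gy)\,\Pi^{xx}\big)+\operatorname{tr}\big(D\psi\,[L(\Pi^{yx})-\Pi^{xy}]\big).$$
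So (4.3)–(4.5) give
$$\Big|\int u\cdot\mathcal L^*\psi\Big|\le C\kappa\big(\|D\psi\|_\infty+h\|D^2\psi\|_\infty\big).\tag{4.7}$$

**Step 4: the projected density is almost constant.** Fix a nonnegative $\zeta_0\in C_c^\infty(D_4)$ with integral $1$, and put $\vartheta_1=\int m\zeta_0$. The definition of $\mathbf a$ gives $|\vartheta_1-\vartheta|\le C\lambda$.

Given $\zeta\in C_c^\infty(D_4)$, we can solve $\operatorname{div}\varphi=\zeta-(\int\zeta)\zeta_0$ by integrating one variable at a time. The solution lies in $C_c^\infty(D_4;\mathbb R^n)$ and satisfies $\|D\varphi\|_\infty\le C\|D\zeta\|_\infty$. By (4.6) and approximation,
$$\Big|\int(m-\vartheta_1)\zeta\Big|\le C\kappa\operatorname{Lip}\zeta\tag{4.8}$$
for all Lipschitz $\zeta$ with compact support in $D_4$.

Apply Lemma 3.1 to $m-\vartheta_1$ with the Laplacian, $b_1=0$ and $b_0=b_2=C\kappa$. It gives
$$|D_2\cap\{|m-\vartheta_1|>t\}|\le C\kappa/t\qquad(t>0).$$
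Since $m\ge0$, the negative part $(m-\vartheta_1)_-$ is at most $2$. Its integral over $D_2$ is therefore at most $C\kappa\log(1/\kappa)$. Using $|s|=s+2s_-$ and (4.8) with a cutoff, we obtain
$$\int_{D_1}|m-\vartheta_1|\le C\kappa\log(1/\kappa).\tag{4.9}$$

By (2.7), $\int_{D_1}m\ge c$. Hence $c\le\vartheta_1\le\frac85$, and $1+m\le C|m-\vartheta_1|$ on $D_1\setminus D^*$. So
$$\int_{D_1\setminus D^*}(1+m)\le C\kappa\log(1/\kappa).\tag{4.10}$$
In particular, $|D^*|\ge c$.

On $D^*$ we may regard $\theta$ as a function of $x$. By (4.5),
$$\int_{D^*}|m-\theta|\le C\int|S-T|\,d\nu'\le C\sqrt\kappa.$$
Together with (4.9), this gives $\int_{D^*}|\theta-\vartheta_1|\le C\sqrt\kappa$. On $D^*$ we have $\theta\ge1$, and $\theta=1$ if $V$ is integral. This proves assertion 3.

**Step 5: approximation of the height.** By (4.1), $\|u\|_{L^1}\le C\lambda$. Apply Lemma 3.1 to (4.7). It gives $u=\vartheta_1v+u_1+u_2$ on $D_2$, with
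$$\|v\|_{C^2}\le C\lambda\le h,\qquad\|u_1\|_{L^1}\le C\kappa,\qquad|\{|u_2|>t\}|\le Ch\kappa/t.$$
We claim that
$$\int_{Z_1}|y-v(x)|\,d\nu\le C\kappa.\tag{4.11}$$
The integrand is at most $2h$ on $\Sigma\cap Z_1$. By (4.10), the set $Z_1\setminus M'$ and the part of $M'$ above $D_1\setminus D^*$ together contribute at most $Ch\kappa\log(1/\kappa)$.

The rest contributes exactly $F(T)\int_{D^*}|u-mv|$, because the fibres above $D^*$ are single points. On $D^*$ we have $|u-mv|\le4h$, and therefore
$$|u-mv|\le|u_1|+\min\{|u_2|,4h\}+h|m-\vartheta_1|.$$
The weak-type bound gives
$$\int_{D_1}\min\{|u_2|,4h\}\le C\int_0^{4h}\min\{1,h\kappa/t\}\,dt\le Ch\kappa\log(1/\kappa).$$
Now (4.9) and (4.2) prove (4.11).

**Step 6: the new plane.** Let $\ell(x)=v(0)+Dv(0)x$, and put $P'=\{y=\ell(x)\}$ and $\vartheta'=\vartheta_1/j(T')$. Then $\vartheta'F(T')\mathcal H^n\llcorner P'$ is the image of $\vartheta_1F(T)\,dx$ under $x\mapsto(x,\ell(x))$.

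If $\eta$ is small and $h\le\eta$, then $B_\eta\subset\{|x|+|y|\le C\eta\}\subset Z_1$. Assertion 2 follows from the bounds on $v$ and $\vartheta_1$, and from (4.5).

Let $\zeta$ be $1$-Lipschitz with support in $B_\eta$, and put $\tilde\zeta(x)=\zeta(x,\ell(x))$. By (4.11), Taylor's theorem and (4.9),
$$\int_{Z_1}|\zeta-\tilde\zeta|\,d\nu\le\int_{Z_1\cap\{|x|\le C\eta\}}|y-\ell(x)|\,d\nu\le C\kappa+C\lambda\eta^2\big(\eta^n+\kappa\log(1/\kappa)\big).$$
By (4.2), this is at most $C\kappa+C\lambda\eta^{n+2}$. By (4.8),
$$\Big|\int_{Z_1}\tilde\zeta\,d\nu-\vartheta_1F(T)\int\tilde\zeta\,dx\Big|\le C\kappa.$$
Hence
$$\mathbf a(0,\eta;P',\vartheta')\le C\eta\lambda+C\eta^{-n-1}(h\lambda+d).$$
Choose $\eta$ so that $C\eta\le\frac12\eta^\sigma$. Then choose $\varepsilon_1$ so that $h\le\eta$ and $C\eta^{-n-1}h\le\frac12\eta^\sigma$. This proves assertion 1. ∎

## 5. Proofs of Theorems A and B

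### 5.1 The first scale

**Lemma 5.1.** *For every $\varepsilon>0$ there is $\delta>0$ such that $(\mathrm H_\delta)$ implies $\mathbf a(0,4;T_0,1)\le\varepsilon$ for some $T_0\in\mathbb G$.*

*Proof.* Let $V_i$ satisfy $(\mathrm H_{\delta_i})$ with $\delta_i\to0$. A subsequence converges to a general varifold $V$ with $\delta_FV=0$ and $\mu(B_4)\le\omega_n4^n$. The bound (2.7) passes to the limit, and $0\in\operatorname{spt}\mu$. It suffices to show that $V$ is a unit-density plane. Indeed, the masses are bounded and the test functions in $\mathbf a$ form a precompact subset of $C_0(B_4)$, so the conclusion then holds along the subsequence.

We first show that if $V$ has a tangent plane $P$ of multiplicity $\vartheta$ at $z\in\operatorname{spt}\mu$, then $\vartheta\ge1$. Suppose $\vartheta<1$, and choose $z_i\in\Sigma_i$ with $z_i\to z$. Given $t>0$, take $r$ small and then $i$ large. Then $\delta_i\le t$, and $V_i$ satisfies $\mathbf a(z_i,r;P,\vartheta)\le t$. Proposition 4.2(3) gives $\vartheta\ge1-C\sqrt t$, which is a contradiction for small $t$.

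Suppose $F\equiv1$. Then $V$ is stationary with positive density, so it is rectifiable [A1]. By the previous paragraph and upper semicontinuity, its density is at least $1$ throughout its support. Equality therefore holds in the monotonicity formula at $0$. So $V$ is a cone with vertex density $1$, and by Allard's theorem it is a unit-density plane.

In the other case, $V=\mu\otimes\delta_T$ for some $T\in\mathbb G$. Stationarity says that $\partial_v\mu=0$ for all $v\in T$. By (2.7), $\mu$ is then a locally finite sum of parallel discs with constant multiplicities. The disc through $0$ has multiplicity at least $1$. By the mass bound, its multiplicity is $1$ and there is no other disc. ∎

### 5.2 Iteration

Fix $\sigma$, taking $\sigma=\frac12$ for Theorem A. Constants may now depend on $\sigma$. Let $\varepsilon>0$ be small in terms of $\sigma$ and $\tau$, and let $\delta\le\min\{\varepsilon,\delta_0\}$ be given by Lemma 5.1. Assume $(\mathrm H_\delta)$, and assume that $V$ is integral or that (1.2) holds.

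For $z\in\Sigma\cap B_3$ and $0<r\le1$, put
$$e(z,r)=r^\sigma\Big(\varepsilon+\int_r^1\mathbf d(z,s)\frac{ds}{s^{1+\sigma}}\Big),\qquad\bar e(z,r)=\frac1r\int_0^re(z,s)\,ds.$$
Since $r^{-\sigma}e(z,r)$ is nonincreasing, $e\le C\bar e\le C\varepsilon$. Fix $z$ and define
$$r_j=\eta^j,\qquad d_j=\int_{r_j/4}^{r_j/2}\mathbf d(z,s)\frac{ds}s,\qquad a_0=4^{n+1}\varepsilon,\qquad a_{j+1}=\eta^\sigma a_j+C_1d_j.$$
Summing the recursion gives
$$a_j\le Ce(z,s)\qquad\text{for }r_{j+2}\le s\le r_j.\tag{5.1}$$

Start with $(P_0,\vartheta_0)=(T_0,1)$. As long as $\vartheta_j\le\frac32$, Proposition 4.2 produces a next pair with
$$\mathbf a(z,r_{j+1};P_{j+1},\vartheta_{j+1})\le a_{j+1},\qquad|T_{j+1}-T_j|+|\vartheta_{j+1}-\vartheta_j|\le C(a_j+d_j).\tag{5.2}$$
If $V$ is integral, assertion 3 of the proposition gives $|\vartheta_j-1|\le C\sqrt\varepsilon$ with a constant independent of $j$. Then $|\vartheta_{j+1}-1|\le C\sqrt\varepsilon+C\varepsilon$. If instead (1.2) holds, then
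$$|\vartheta_{j+1}-1|\le C\sum_i(a_i+d_i)\le C\varepsilon.$$
In both cases $\vartheta_{j+1}\in[\frac12,\frac32]$, so the iteration never stops.

For $r_{j+1}<r\le r_j$, write $P(z,r),T(z,r),\vartheta(z,r)$ for $P_j,T_j,\vartheta_j$. Then
$$\mathbf a\big(z,r;P(z,r),\vartheta(z,r)\big)\le Ce(z,r).\tag{5.3}$$

We next derive a uniform height bound with no loss of exponent. By Lemma 4.1(i), $\operatorname{dist}(z,P_i)\to0$. Compare $P_i$ with $P_{i+1}$ in $B_{r_{i+1}}(z)$ by Lemma 4.1(iii), and sum using (5.1). This gives
$$\operatorname{dist}(z,P(z,r))\le C\sum_{i\ge j}a_ir_i\le Cr\,\bar e(z,r).$$
Now let $z\in\Sigma\cap B_2$ and $w\in\Sigma\cap B_{r/2}(z)$. Comparing $P(z,r)$ with $P(w,r/2)$ in $B_{r/2}(w)$ gives
$$|T(z,r)-T(w,\tfrac r2)|+|\vartheta(z,r)-\vartheta(w,\tfrac r2)|+\frac{\operatorname{dist}(w,P(z,r))}r\le C\big(\bar e(z,r)+\bar e(w,r)\big).\tag{5.4}$$
In the other direction, Lemma 4.1(ii) gives
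$$\operatorname{dist}(\cdot,\Sigma)\le Cr\,e(z,r)^{1/(n+1)}\qquad\text{on }P(z,r)\cap B_{r/2}(z).\tag{5.5}$$

Finally, rectifiability gives $\mathbf a(z,r;z+S(z),\theta(z))\to0$ as $r\to0$ for $\mu$-a.e. $z$. At such points of $\Sigma\cap B_3$, Lemma 4.1(iii) yields
$$|S(z)-T(z,r)|+|\theta(z)-\vartheta(z,r)|\le Ce(z,r)+o(1).\tag{5.6}$$
Also $\mathcal H^n(\Sigma\setminus M)=0$, by (2.7) and the standard density comparison theorem.

### 5.3 Proof of Theorem A

By (5.6), $\theta<2$ a.e. in $B_3$, so $\theta=1$ there. Put $\gamma=\eta$. For $r_{j+2}<r\le r_{j+1}$, Proposition 4.2(2) gives
$$\int_{B_r(z)}|S-T_j|^2d\mu\le C\varepsilon r^n.$$
Approximate the indicator of $B_r(z)$ from above and below by Lipschitz functions with a transition layer of width $\sqrt\varepsilon\,r$. Since $a_j\le C\varepsilon$, $|\vartheta_j-1|\le C\sqrt\varepsilon$ and $\operatorname{dist}(z,P_j)\le C\varepsilon r$, we get
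$$|\nu(B_r(z))-F(T_j)\omega_nr^n|\le C\sqrt\varepsilon\,r^n.$$
These two estimates prove (a).

For (b) and (c) we use the theorems of Reifenberg and David–Toro in the following form [DT, Theorems 1.1 and 1.13].

> For $0<\tau<\frac1{10}$ there is $\varepsilon_R>0$ with the following property. Let $E\subset\mathbb R^N$ be closed, with $0\in E$. Suppose that for all $z\in E\cap B_{10}$ and $0<r\le10$ there is an $n$-plane $P\ni z$ with $\operatorname{dist}(\cdot,P)\le\varepsilon_Rr$ on $E\cap B_r(z)$ and $\operatorname{dist}(\cdot,E)\le\varepsilon_Rr$ on $P\cap B_r(z)$. Then $E\cap B_1=g(P_*)\cap B_1$ for an $n$-plane $P_*$ and a bijection $g$ of $\mathbb R^N$ with $\frac14|x-y|^{1+\tau}\le|g(x)-g(y)|\le3|x-y|^{1-\tau}$ for $|x-y|\le1$.
>
> Put $\beta(z,r)=r^{-1}\inf_{P\ni z}\sup_{E\cap B_r(z)}\operatorname{dist}(\cdot,P)$. If in addition $\sum_{j\ge0}\beta(z,10^{-j})^2$ is bounded on $E\cap B_{10}$, then $g$ is bi-Lipschitz.

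For $z\in\Sigma\cap B_2$ and $r\le\frac14$, translate $P(z,4r)$ so that it passes through $z$. By (5.4) and (5.5), this plane approximates $\Sigma$ in $B_r(z)$, in both directions, to within $C\varepsilon^{1/(n+1)}r$. Apply the quoted theorem to $E=100(\Sigma\cap\overline B_2)$. This proves (b).

In (c) we may assume $\omega\le\delta$. Define $e_\omega$ and $\bar e_\omega$ as above, with $\omega(s)$ in place of $\mathbf d(z,s)$. If $\omega\to0$, both tend to $0$ as $r\to0$. By (5.4) and (5.5), the quoted theorem then applies with any $\tau$ in sufficiently small balls.

In the variable $\log r$, the maps $\omega\mapsto e_\omega-\varepsilon r^\sigma$ and $e_\omega\mapsto\bar e_\omega$ are convolutions with integrable kernels. Therefore
$$\int_0^1\bar e_\omega^{\,2}\frac{dr}r\le C\varepsilon^2+C\int_0^1\omega^2\frac{dr}r.$$
By (5.4), the $\beta$-numbers of $\Sigma$ satisfy $\beta(z,r)\le C\bar e_\omega(2r)$. Since $r\bar e_\omega(r)$ is nondecreasing, the integral above bounds the required sum of squares. This proves (c). ∎

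### 5.4 Proof of Theorem B

Let $\Omega_\varepsilon\le\Omega$ be defined like $\Omega$, with $\varepsilon$ in place of $\tau$. By Fubini's theorem,
$$\bar e(z,r)\le\int_0^re(z,s)\frac{ds}s=\frac{\Omega_\varepsilon(z,r)}\sigma\le C\varepsilon.$$
By (5.1) and (5.2), $T(z,r)$ and $\vartheta(z,r)$ have limits $T_z$ and $\vartheta_z$ as $r\to0$, and
$$|T(z,r)-T_z|+|\vartheta(z,r)-\vartheta_z|\le C\Omega_\varepsilon(z,r).$$
In particular, $|T_z-T_0|+|\vartheta_z-1|\le C\varepsilon$. Dominated convergence gives $\Omega_\varepsilon(z,r)\to0$ for each $z$. So by (5.6), $T_z=S(z)$ and $\vartheta_z=\theta(z)$ almost everywhere.

For distinct $z,w\in\Sigma\cap\overline B_{1/8}$, use (5.4) with $r=4|z-w|$. Since $\Omega_\varepsilon(z,4s)\le4\Omega_\varepsilon(z,s)$, we obtain
$$|T_z-T_w|+|\vartheta_z-\vartheta_w|+\frac{\operatorname{dist}(w-z,T_z)}{|w-z|}\le C\big(\Omega_\varepsilon(z,|z-w|)+\Omega_\varepsilon(w,|z-w|)\big).\tag{5.7}$$
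This proves (1.3). It also shows that $\Sigma\cap\overline B_{1/8}$ is the graph of a $C\varepsilon$-Lipschitz map $f$ over a compact set $K\subset T_0$, with $0\in K$ and $f(0)=0$.

We claim that $T_0\cap B_{1/20}\subset K$. Suppose that $x_0$ lies in this disc but not in $K$, and let $x_1$ be a nearest point of $K$. Then $|x_1|<\frac1{10}$, so $z=x_1+f(x_1)\in B_{1/9}$. Put $v=(x_0-x_1)/|x_0-x_1|$. For small $r$, (5.4) and (5.5) give a point of $\Sigma$ within $C\varepsilon^{1/(n+1)}r$ of $z+\frac r4v$. Its projection to $T_0$ lies in $K$ and is closer to $x_0$ than $x_1$ is. This contradiction proves the claim.

If $\mathbf d\le\omega$ with $\int_0^1\omega\frac{dr}r<\infty$, then $\Omega(z,r)\to0$ uniformly in $z$. By (5.7), $f$ is then $C^1$ with tangent planes $T_z$, and $\theta$ is continuous. If $\mathbf d\le\alpha\delta r^\alpha$ with $\alpha<\sigma$, then $\Omega(z,r)\le C_{\alpha,\sigma}\tau r^\alpha$, which gives the Hölder estimates. ∎

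## 6. Sharpness

Let $\Phi:\mathbb R^n\to\mathbb R^N$ be $2$-bi-Lipschitz, and let $V=\mathbf v(\Phi(\mathbb R^n),\theta)$ with $\theta\le2$. For an injective linear map $\xi$ with image $S$ and Jacobian $J\xi$, put $G(\xi)=F(S)\,J\xi\;\xi^{-1}\Pi_S$. The area formula gives
$$\delta_FV(X)=\int(\theta\circ\Phi)\operatorname{tr}\big(G(D\Phi)\,D(X\circ\Phi)\big)\,dx.$$
The map $G$ is locally Lipschitz, and $\int D(X\circ\Phi)\,dx=0$. So for every $2$-bi-Lipschitz linear map $\xi_0$ and every constant $\vartheta$,
$$|\delta_FV(X)|\le C\int\big(|D\Phi-\xi_0|+|\theta\circ\Phi-\vartheta|\big)\,|D(X\circ\Phi)|\,dx.\tag{6.1}$$
In particular, a $C^{1,\alpha}$ graph of small slope with $C^{0,\alpha}$ multiplicity has $\mathbf d(z,r)\le Cr^\alpha$. Thus the Hölder statement of Theorem B has a converse, and its exponent is optimal.

**Proof of Theorem C(a).** We raise the density of a plane slowly from $1$ to $2$, and then split it into two sheets.

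Let $t,r_1>0$ be small. Since the Dini integral diverges, there is $r_0\in(0,r_1)$ with $t\int_{r_0}^{r_1}\omega(s)\frac{ds}s=\log2$. Put
$$b=t\omega\mathbf 1_{(r_0,r_1)},\qquad\theta_0(x)=\exp\int_{|x|}^\infty b(s)\frac{ds}s,\qquad V_0=\mathbf v(\mathbb R^n,\theta_0).$$
Then $\theta_0=2$ for $|x|\le r_0$, and $\theta_0=1$ for $|x|\ge r_1$.

Write $\hat x=x/|x|$. For a bounded radial function $\varphi$ vanishing near $0$, we have $\operatorname{div}(\varphi(I-\hat x\otimes\hat x))=-(n-1)\varphi\hat x/|x|$ in the sense of distributions. Hence the matrix field
$$\theta_0I-\frac{\theta_0\,b(|x|)}{n-1}(I-\hat x\otimes\hat x)$$
is divergence free on $\mathbb R^n$. It follows that
$$|\delta V_0(X)|\le\int b(|x|)\,\|DX\circ S\|\,d\mu_{V_0}.$$

Let $X$ be supported in $B_r(z)$. If $|z|<2r$, then $b\le t\omega(3r)\le3t\omega(r)$ on this ball. If $|z|\ge2r$, then $|\nabla\theta_0|\le2t\omega(r)/r$ on $B_r(z)\cap\mathbb R^n$, and we subtract a constant from $\theta_0$ instead. In both cases $V_0$ satisfies (1.1) with modulus $Ct\omega$.

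Choose $f\in C_c^\infty(\{|x|<r_0\})$ with $f(0)=0$ and $f(x)>0$ for $0<|x|<r_0/2$. Let $V_f$ be the unit-density graph of $fe_{n+1}$. By (6.1), $V_f$ satisfies (1.1) with modulus $Cr\|D^2f\|_\infty$. If $\|f\|_{C^2}$ is small enough, this is at most $t\omega(r)$ for $r\le4$. Put
$$V=V_0-\mathbf v(\mathbb R^n,1)+V_f.$$
This varifold has multiplicity at least $1$. Moreover $\delta V=\delta V_0+\delta V_f$, $V_0\le2V$ and $V_f\le V$. So $V$ satisfies (1.1) in $B_4$ with modulus $Ct\omega$. Its mass in $B_4$ is at most $\omega_n4^n+Cr_1^n$. All the hypotheses therefore hold when $t$ and $r_1$ are small.

Near $0$, the support consists of two $n$-discs meeting only at $0$. It is not a manifold there. ∎

**Proof of Theorem C(b).** Let $R_\phi$ be the rotation by the angle $\phi$ in the $(e_1,e_{n+1})$-plane. For small $t>0$, put
$$\phi(s)=t\int_s^1\omega(u)\frac{du}u,\qquad\Phi(x)=R_{\phi(|x|)}x,\qquad\Phi(0)=0.$$
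This map is $(1+t)$-bi-Lipschitz and preserves $|x|$. Let $V=\mathbf v(\Phi(\mathbb R^n),1)$. Its mass ratio in $B_4$ is at most $(1+t)^n$.

Since $0\le\omega'(s)\le\omega(s)/s$ a.e., we have $|D^2\Phi(x)|\le Ct\omega(|x|)/|x|$. So $D\Phi$ oscillates by at most $Ct\omega(r)$ on any ball $B_{2r}(x_0)$ with $|x_0|\ge4r$. Every other ball of radius $2r$ lies in $\{|x|<6r\}$, where
$$|D\Phi(x)-R_{\phi(6r)}|\le Ct\omega(r)\big(1+\log(6r/|x|)\big).$$
In both cases (6.1) gives $\mathbf d(z,r)\le Ct\omega(r)$. So the hypotheses hold for small $t$.

Fix $T\in\mathbb G$. The determinant of $T\circ R_\phi:\mathbb R^n\to T$ changes sign when $\phi$ increases by $\pi$. Since $\phi(s)\to\infty$ as $s\to0$, this determinant vanishes at $\phi=\phi(s)$ for arbitrarily small $s$. Hence $\Sigma\setminus\{0\}$ contains points arbitrarily close to $0$ whose projection to $T$ is $0$. So $\Sigma$ is not a graph over $T$ near $0$. ∎
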